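# Random transpositions: the law on the giant component, the optimal path coupling, and the sharp hitting-time error

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in total variation, the law of the random transposition walk on the giant component of its graph throughout the supercritical phase. It is a uniform permutation reweighted by explicit cycle weights. Berestycki's conjecture that this law is asymptotically uniform therefore holds when $t/n\to\infty$ and fails at every linear time. We deduce the best possible contraction coefficient of a path coupling run for $cn/2$ steps. We also show that, when the last card is first touched, the distance to uniformity is $(0.610\ldots+o(1))\log n/n$.

## 1. Introduction

Let $X_t=\tau_1\cdots\tau_t\in S_n$, where $\tau_i=(u_i\,v_i)$ and all $u_i,v_i$ are independent and uniform in $[n]$. A step with $u_i=v_i$ is *lazy*. Let $\Lambda_t$ be the vertex set of the largest component of the multigraph with edges $u_iv_i$, $i\le t$, with ties broken by least label. Let $r_t$ be the number of non-lazy steps inside $\Lambda_t$.

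Put $c=2t/n$. For $c>1$, let $\theta=\theta(c)$ be the positive root of $1-\theta=e^{-c\theta}$. Uniform measures are denoted by $U$, and $N_k(\sigma)$ is the number of $k$-cycles of $\sigma$.

### Previous results

**Mixing and coupling.** Blumberg [Bl] showed that a path coupling contracts by a constant factor in $O(n)$ steps, and deduced mixing in $O(n\log n)$ steps. The cutoff at $\frac12n\log n$ is due to Diaconis and Shahshahani [DS], and its profile to Teyssier [T]. Coupling proofs of cutoff were given by Berestycki, Schramm and Zeitouni [BSZ] and by Berestycki and Şengül [BS]. For the non-lazy walk, [BS] placed the optimal contraction coefficient between $\theta^4$ and $\theta^2$, and conjectured the value $\theta^2$.

**The giant component.** For $c$ bounded below by a constant greater than $1$, Schramm [S] proved that the cycle lengths divided by $|\Lambda_t|$ converge to the Poisson–Dirichlet law $PD(1)$. He asked what happens near $c=1$. Berestycki conjectured that, in Schramm's range and given $\Lambda_t$, the permutation $X_t|_{\Lambda_t}$ is asymptotically uniform in total variation [T, Conjecture 1.3]. Jain and Sawhney [JS] proved this, with error $n^{-1+o(1)}$, for
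$$|t-\tfrac12n\log n|\le n(\tfrac14\log\log n-\log\log\log n).$$
Expected cycle counts were computed by Berestycki and Kozma [BK].

**The hitting time.** Let $T$ be the first time at which every card has appeared among the $u_i,v_i$. The main theorem of [JS] is
$$d_{TV}(X_T,U)\le\exp\big(-(\log n)^{1/2+o(1)}\big).$$

### New results

For $x>0$ put
$$a=\frac{x}{1-e^{-x}},\qquad b=\frac{x}{e^x-1},\qquad w_k=\mathbb P(kb<\Gamma_k<ka),$$
where $\Gamma_k$ is a sum of $k$ independent mean-one exponential variables. Let $w(\sigma)=\prod_kw_k^{N_k(\sigma)}$. Let $\nu_x$ be the probability measure proportional to $w$ on the permutations of a given finite set. Let $\nu_x^{(r)}$ be $\nu_x$ conditioned on sign $(-1)^r$. If $x=c\theta$, then $a=c$ and $b=c(1-\theta)$.

**Theorem 1 (the law on the giant).** *Suppose $(c-1)^3n\to\infty$, and let $x=c\theta(c)$.*

*(a) Given $\Lambda_t$, $r_t$ and the other $t-r_t$ steps, the total variation distance between the law of $X_t|_{\Lambda_t}$ and $\nu_x^{(r_t)}$ tends to $0$ in probability.*

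*(b) The ranked cycle lengths of $X_t|_{\Lambda_t}$, divided by $|\Lambda_t|$, converge in law to $PD(1)$.*

*(c) Suppose $c\to c_0\in(1,\infty]$. Given $\Lambda_t$ alone, the distance of $X_t|_{\Lambda_t}$ from uniform tends in probability to $\Delta(c_0)$, where $\Delta(\infty)=0$ and*
$$\Delta(c)=d_{TV}\Big(\bigotimes_{k\ge1}\mathrm{Poi}(w_k/k),\ \bigotimes_{k\ge1}\mathrm{Poi}(1/k)\Big)\in(0,1).$$
*Moreover, $\Delta(c)\sim ce^{-c-1}$ as $c\to\infty$.*

Thus the giant component is mixed to any fixed accuracy after $O(n)$ steps, and Berestycki's conjecture holds exactly when $t/n\to\infty$. At linear times, the number of fixed points in the giant is asymptotically Poisson with mean $w_1=e^{-c(1-\theta)}-e^{-c}<1$. Part (b) extends Schramm's theorem down to the critical window.

Let $d$ be the transposition distance on $S_n$, and $W_1$ the associated transportation distance. The best contraction coefficient that any $t$-step path coupling can achieve is
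$$\kappa_t=1-\max_{\sigma\ne\sigma'}\frac{W_1(\sigma X_t,\sigma'X_t)}{d(\sigma,\sigma')}.$$

**Theorem 2 (the optimal path coupling).** *Fix $c>1$ and let $t=\lfloor cn/2\rfloor$.*

*(a) We have $\kappa_t\to\theta^2(1-e^{-c})$. The optimum is attained by a coupling under which neighbours end up equal or neighbours.*

*(b) For the rate-one continuous-time walk, $\kappa_t\to\theta^2$.*

*(c) For the non-lazy discrete-time walk, with the maximum taken over pairs at even distance as in [BS], $\kappa_t\to\theta^4$.*

Part (a) is the sharp form of the contraction behind Blumberg's theorem. It bounds the distance to uniformity after $kt$ steps by $n(1-\kappa_t)^k$, which gives the mixing time $(\frac12+o(1))n\log n$ on letting $c\to\infty$. The value conjectured in [BS] is correct in continuous time, but not in the setting where it was stated. The lower bound in (c) is theirs.

**Theorem 3 (the hitting time).** *Let $Z_1\sim\mathrm{Poi}(1)$ and $Z_2\sim\mathrm{Poi}(1/2)$ be independent. Then*
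$$d_{TV}(X_T,U)\sim\tfrac14\,\mathbb E|4Z_2-Z_1-1|\cdot\frac{\log n}{n}=0.610\ldots\frac{\log n}{n}.$$

The proofs are not purely coupling arguments. They use one character identity, though no character estimates, to study products of transpositions conditioned on connectivity. Such products are counted by Hurwitz numbers; see [CLW, LT] for other high-genus regimes.

**Conventions.** The positive constants $\gamma$ and $C$ are absolute unless subscripted, and may change from line to line. We pass to subsequences freely. Put
$$\eta=\min(1,x^2),\qquad\psi=\min(x,x^2),\qquad\zeta=(1-b)(1-e^{-x}),\qquad\varsigma(z)=2\sinh(z/2).$$
We have
$$b<1<a,\quad a-b=x,\quad b/a=e^{-x},\quad 1-b\asymp1-e^{-x}\asymp\sqrt\eta .$$
A sequence $(m,x)$ is *admissible* if $m\eta\to\infty$. The variable $G$ is geometric, with $\mathbb P(G\ge y)=e^{-xy}$ for integers $y\ge0$, and is independent of everything else.

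## 2. The weighted measures

**Lemma 4.** *We have*
$$1-w_k=\mathbb P(G+\mathrm{Poi}(kb)\ge k)\le(be^{1-b})^k\le e^{-\gamma\eta k},\tag{1}$$
$$w_k\le C(\eta k)^{1/4},\qquad\sum_{k\ge1}\frac{1-w_k}{k}=-\log\zeta.\tag{2}$$

*Proof.* We have $1-w_k=\mathbb P(\mathrm{Poi}(kb)\ge k)+\mathbb P(\mathrm{Poi}(ka)<k)$. Since $ae^{-a}=be^{-b}$,
$$\mathbb P(\mathrm{Poi}(ka)=i)=e^{-x(k-i)}\,\mathbb P(\mathrm{Poi}(kb)=i).$$
This gives the equality in (1). With $Y=\mathrm{Poi}(kb)-k$, that probability is $\mathbb E\min(1,e^{xY})$. As $1<1/b<e^x$, it is at most $\mathbb Eb^{-Y}=(be^{1-b})^k\le e^{-k(1-b)^2/2}$.

The density of $\Gamma_k$ is at most $C/\sqrt k$, so $w_k\le\min(1,Cx\sqrt k)\le C(\eta k)^{1/4}$.

For $u\ne1$, let $u_*<1$ solve $u_*e^{-u_*}=ue^{-u}$. Differentiating the tree series $\sum_k k^{k-1}z^k/k!$ gives
$$\sum_k\frac{(ku)^{k-1}e^{-ku}}{(k-1)!}=\frac{u_*}{u(1-u_*)}.$$
This equals $1/(1-u)$ for $u<1$ and $\theta'(u)/\theta(u)$ for $u>1$. Its integral over $(0,b)\cup(a,\infty)$ is the sum in (2), and $\theta(a)=1-e^{-x}$. ∎

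Call $\sigma$ **$B$-sparse** if its cycle lengths $k_1\le k_2\le\cdots$ satisfy $\eta k_i\ge i^2/B$ for every $i$.

**Lemma 5.** *Let $(m,x)$ be admissible, and consider $\nu_x$ on $S_m$.*

*(a) For either sign, $\mathbb E_U[w;\ \mathrm{sgn}=\pm1]\sim\zeta/2$.*

*(b) For large $m$, $\nu_x(\sigma\text{ is not }B\text{-sparse})\le CB^{-1/4}$.*

*(c) On $B$-sparse permutations, $w\ge\gamma_B$, and replacing $x$ by $x'\sim x$ changes $w$ by $o(1)$ uniformly. Consequently $d_{TV}(\nu_x,\nu_{x'})\to0$.*

*(d) Under $\nu_x$ conditioned on either sign, the ranked cycle lengths divided by $m$ converge to $PD(1)$.*

*Proof.* (a) Let $e_k$ and $o_k$ be the contributions to $\mathbb E_Uw$ on $S_k$ from permutations with an even and an odd number of cycles. Their generating functions are $\cosh F$ and $\sinh F$, where $F(z)=\sum_kw_kz^k/k$. For $z=e^{-\lambda/m}$ with $\lambda>0$ fixed, Lemma 4 gives
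$$e^{F(z)}=\frac{\zeta}{1-z}\exp\Big(\sum_k(1-w_k)\frac{1-z^k}{k}\Big)=\frac{\zeta}{1-z}\,e^{O(\lambda/(\eta m))}\sim\frac{\zeta m}{\lambda}\to\infty.$$
By the continuity theorem for Laplace transforms of measures [F, XIII.1], both $\sum_{k\le um}e_k$ and $\sum_{k\le um}o_k$ are asymptotic to $u\zeta m/2$ for each $u>0$.

Differentiating the generating function gives $me_m=\sum_{k=1}^mw_ko_{m-k}$. Here $w_k\le1$, and $w_k\to1$ uniformly for $k\ge\delta m$, for every $\delta>0$. Hence $e_m\sim\zeta/2$, and likewise $o_m\sim\zeta/2$.

(b) Put $z_k=e_k+o_k$. By (a), $z_{m-k}\sim z_m$ uniformly for $k\le m/2$. In that range,
$$\mathbb E_{\nu_x}N_k=\frac{w_kz_{m-k}}{kz_m}\le\frac{2w_k}{k}.$$
At most one cycle is longer than $m/2$. So, by (2), the expected number of cycles of length at most $y$ is at most $C(\eta y)^{1/4}$, for every $y>0$.

If sparseness fails at an index $i\in[2^l,2^{l+1})$, then at least $2^l$ cycles have length at most $4^{l+1}/(B\eta)$. This has probability at most $CB^{-1/4}2^{-l/2}$. Sum over $l\ge0$.

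(c) By (1), $1-w_{k_i}\le e^{-\gamma i^2/B}$, which gives the lower bound. By dominated convergence over $i$, continuity follows once we show $\sup_k|w_k(x)-w_k(x')|\to0$.

If $x\to\infty$, this follows from (1). If $x$ is bounded, the difference is at most $\min(C\sqrt k\,|x-x'|,\,e^{-\gamma\eta k})$, which tends to $0$ uniformly in $k$. The last assertion follows from (a), (b) and $\zeta(x')\sim\zeta(x)$.

(d) By (a), the cycle containing a given point has length $k$ with probability $(1+o(1))/m$, uniformly for $\delta m\le k\le(1-\delta)m$. Given this cycle, the rest of the permutation has law $\nu_x$ conditioned on a sign. Iterating gives uniform stick-breaking. ∎

## 3. An exact formula

A sequence of transpositions of $[m]$ is *connected* if it forms a connected multigraph on $[m]$. Let $A_m(r)$ be the number of connected sequences of length $r$, and $H_r(\sigma)$ the number of these with product $\sigma$. For $s>0$ put $x=sm$ and
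$$K_s(\sigma)=\sum_rH_r(\sigma)\frac{s^r}{r!},\qquad R_x(\sigma)=\frac{m!\,K_s(\sigma)}{\varsigma(x)^{m-1}}.$$
If each pair is transposed at rate one, then at time $s$
$$\mathbb P(\text{connected, with product }\sigma)=e^{-s\binom m2}K_s(\sigma)=(1-e^{-x})^{m-1}\frac{R_x(\sigma)}{m!}.\tag{3}$$

Define matrices indexed by integers $y,y'\ge0$ by
$$M_k(y,y')=e^{-sk(y+y'+1)/2}\,\frac{\varsigma(sk)^{k+y'-y}}{(k+y'-y)!},$$
with the convention $1/l!=0$ for $l<0$.

Let $\Pi(\sigma)$ be the set of cyclically ordered partitions of $[m]$ into nonempty $\sigma$-invariant blocks. For $\pi\in\Pi(\sigma)$, write $\alpha=(\alpha_1,\dots,\alpha_p)$ for the block sizes, rotated so that a largest block is last. Call $j=m-\alpha_p$ the *deficiency* of $\pi$.

**Lemma 6.** $\displaystyle K_s(\sigma)=\sum_{\pi\in\Pi(\sigma)}(-1)^{p-1}\operatorname{Tr}(M_{\alpha_1}\cdots M_{\alpha_p}).$

This identity is a form of the Schur expansion of Hurwitz numbers [O1], and a discrete analogue of Okounkov's formula in [O2].

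*Proof.* Let $\mathsf p_\sigma$, $\mathsf h_k$ and $\mathsf s_\lambda$ be the power-sum, complete and Schur symmetric functions. By Frobenius, the sum of all transpositions acts in the irreducible representation $\lambda$ as the scalar $\mathrm{cont}(\lambda)$, the sum of the contents of its boxes. Fourier inversion and the exponential formula give
$$\exp\Big(\sum_{m\ge1}\frac1{m!}\sum_{\sigma\in S_m}K_s(\sigma)\mathsf p_\sigma\Big)=\sum_\lambda\frac{\dim\lambda}{|\lambda|!}\,e^{s\,\mathrm{cont}(\lambda)}\,\mathsf s_\lambda.\tag{4}$$

Restrict the right side to partitions with at most $N$ rows. This does not change terms of degree at most $N$. For such $\lambda$,
$$\mathsf s_\lambda=\det(\mathsf h_{\lambda_i-i+i'}),\qquad\frac{\dim\lambda}{|\lambda|!}=\det\frac1{(\lambda_i-i+i')!},\qquad\mathrm{cont}(\lambda)=\sum_{i\le N}\big(f(\lambda_i-i)-f(-i)\big),$$
where $f(y)=y(y+1)/2$ and the determinants are $N\times N$. By Cauchy–Binet, the restricted sum equals $\det(\sum_{k\ge0}\mathsf h_kD_k)$, where
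$$D_k(i,i')=\frac{e^{sk((k+1)/2-i)}}{(k+i'-i)!},\qquad1\le i,i'\le N.$$

The matrix $D_0$ is unitriangular, with inverse $\big((-1)^{i'-i}/(i'-i)!\big)$. So the determinant equals $\det(I+\sum_{k\ge1}\mathsf h_kD_0^{-1}D_k)$, where
$$(D_0^{-1}D_k)(i,i')=\sum_{l=i}^N\frac{(-1)^{l-i}\,e^{sk((k+1)/2-l)}}{(l-i)!\,(k+i'-l)!}.$$
By the binomial theorem, this entry equals $M_k(i-1,i'-1)$ once $N\ge k+i'$. For every $N$ its modulus is at most $C_{k,s}e^{-si}$. Hence traces of products converge as $N\to\infty$.

Using $\log\det=\operatorname{Tr}\log$, the logarithm of (4) is
$$\sum_{p\ge1}\frac{(-1)^{p-1}}p\sum_{\alpha_1,\dots,\alpha_p\ge1}\mathsf h_{\alpha_1}\cdots\mathsf h_{\alpha_p}\operatorname{Tr}(M_{\alpha_1}\cdots M_{\alpha_p}).$$
Finally, $\mathsf h_k=\frac1{k!}\sum_{\sigma\in S_k}\mathsf p_\sigma$. Thus $m!\,\mathsf h_{\alpha_1}\cdots\mathsf h_{\alpha_p}$ is the sum of $\mathsf p_\sigma$ over all pairs consisting of $\sigma\in S_m$ and an ordered $\sigma$-invariant partition with sizes $\alpha$. Compare coefficients. ∎

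Put $W(\alpha)=m!\,\varsigma(x)^{1-m}\operatorname{Tr}(M_{\alpha_1}\cdots M_{\alpha_p})$, so that
$$R_x(\sigma)=\sum_{\pi\in\Pi(\sigma)}(-1)^{p-1}W(\alpha).\tag{5}$$
Also put
$$\Omega_\varphi(\alpha)=\Big(\sum_i\frac{|\varsigma(s\alpha_ie^{\mathrm i\varphi})|}{\varsigma(x)}\Big)^m.$$

**Lemma 7.** *(a) Place $m$ independent points in $[0,m]$ with density $be^{su}/m$, and let $\Xi(u)$ count those in $[0,u]$. With $q_i=\alpha_1+\dots+\alpha_i$,*
$$W(\alpha)=\mathbb P\big(G+\Xi(q_i)\ge q_i\text{ for all }i<p\big).$$

*(b) $W(\alpha)\le\Omega_0(\alpha)\le\cosh(x/4)^{-2j/3}\le e^{-\gamma\psi j}$.*

*(c) For $|\varphi|\le\pi/2$,*
$$|\varsigma(xe^{\mathrm i\varphi})\,K_{se^{\mathrm i\varphi}}(\sigma)|\le\frac{\varsigma(x)^m}{m!}\sum_{\pi\in\Pi(\sigma)}\Omega_\varphi(\alpha).$$

*Proof.* The trace is a sum over closed paths $y_0,\dots,y_p=y_0$ in the nonnegative integers. Put $d_i=\alpha_i+y_i-y_{i-1}$, so that $\sum d_i=m$. The weight of a path is
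$$e^{-x/2-sQ}\prod_i\frac{\varsigma(s\alpha_i)^{d_i}}{d_i!},\qquad Q=\sum_i\alpha_i\frac{y_{i-1}+y_i}2=my_0+\sum_id_i\frac{m-q_{i-1}-q_i}2.$$

(a) The probability that one point lies in $(q_{i-1},q_i]$ is
$$P_i=\frac{e^{sq_i}-e^{sq_{i-1}}}{e^x-1}=\frac{\varsigma(s\alpha_i)}{\varsigma(x)}\,e^{s(q_{i-1}+q_i-m)/2}.$$
So the path contributes $(1-e^{-x})e^{-xy_0}\,m!\prod_iP_i^{d_i}/d_i!$ to $W(\alpha)$. This is the probability that $G=y_0$ and that the interval counts are the $d_i$. The constraint $y_i\ge0$ reads $G+\Xi(q_i)\ge q_i$.

(c) For fixed $(d_i)$, sum over vertical translates of the path. This gives
$$\varsigma(x)\operatorname{Tr}(M_{\alpha_1}\cdots M_{\alpha_p})=\sum_{d_1+\dots+d_p=m}e^{-sQ_0}\prod_i\frac{\varsigma(s\alpha_i)^{d_i}}{d_i!},$$
where $Q_0\ge0$ is the value of $Q$ for the translate with minimum $0$. Lemma 6 now expresses $\varsigma(sm)K_s(\sigma)$ as a finite sum of entire functions, and that expression holds for all complex $s$. When $\operatorname{Re}s\ge0$ we have $|e^{-sQ_0}|\le1$. The multinomial theorem gives (c), and also $W\le\Omega_0$.

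(b) Some subcollection of the $\alpha_i$ has sum $k\in[j/3,m/2]$. Indeed, if $j\le m/2$, take $k=j$. Otherwise all parts are below $m/2$, so some subcollection has sum in $[m/3,2m/3]$; take it or its complement. Superadditivity of $\varsigma$ and convexity of $\log\cosh$ give
$$\sum_i\frac{\varsigma(s\alpha_i)}{\varsigma(x)}\le\frac{\varsigma(sk)+\varsigma(x-sk)}{\varsigma(x)}=\frac{\cosh((1-2k/m)x/4)}{\cosh(x/4)}\le\cosh(x/4)^{-2k/m}.\qquad∎$$

Suppose $\sigma$ is $B$-sparse and $\eta j\le u$. Every cycle outside the last block is then among the at most $\sqrt{Bu}$ cycles of length at most $u/\eta$. So there are at most $(1+\sqrt{Bu})^{\sqrt{Bu}}=e^{o(u)}$ such partitions. Consequently, for any fixed $\gamma>0$ and uniformly in $m$, $x$ and $B$-sparse $\sigma$,
$$\sum_{\pi\in\Pi(\sigma)}e^{-\gamma\eta j}\le C_B,\qquad\sum_{\pi:\ \eta j>A}e^{-\gamma\eta j}\longrightarrow0\quad(A\to\infty).\tag{6}$$

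## 4. Asymptotics of $R_x$

The next identity is an instance of the Wiener–Hopf factorisation of Spitzer and Baxter.

**Lemma 8.** *Let $(Y_i)_{i\in J}$ be finitely many independent integer-valued variables. Summing over ordered partitions $(J_1,\dots,J_l)$ of $J$,*
$$\sum(-1)^l\,\mathbb P\Big(G+\sum_{i\in J_1\cup\dots\cup J_h}Y_i\ge0\text{ for all }h\le l\Big)=\prod_{i\in J}\big(-\mathbb P(G+Y_i\ge0)\big).$$

*Proof.* Take commuting variables $\varepsilon_i$ with $\varepsilon_i^2=0$, and put $f(y)=\sum_i\varepsilon_i\mathbb P(Y_i=y)$. Exponentials of functions on $\mathbb Z$ are taken under convolution. Let $\mathcal T(f)=(f(y'-y))_{y,y'\ge0}$, and let $g$ be the law of $G$, viewed as a row vector. By the geometric series, the left side is the coefficient of $\prod_i\varepsilon_i$ in $g\,\mathcal T(e^f)^{-1}\mathbf 1$.

Let $f_+$ and $f_-$ be the restrictions of $f$ to $y\ge0$ and $y<0$. We have $\mathcal T(f_1*f_2)=\mathcal T(f_1)\mathcal T(f_2)$ whenever $f_1$ is supported on $y\ge0$ or $f_2$ is supported on $y\le0$. Hence
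$$\mathcal T(e^f)^{-1}=\mathcal T(e^{-f_-})\,\mathcal T(e^{-f_+}).$$
The vector $g$ is a left eigenvector of the first factor, with eigenvalue $\exp(-\sum_{y<0}f(y)e^{xy})$. The vector $\mathbf 1$ is a right eigenvector of the second, with eigenvalue $\exp(-\sum_{y\ge0}f(y))$. The product of these eigenvalues is $\prod_i(1-\varepsilon_i\mathbb P(G+Y_i\ge0))$. ∎

**Proposition 9.** *If $(m,x)$ is admissible, then $R_x(\sigma)\sim w(\sigma)$ uniformly over $B$-sparse $\sigma$.*

*Proof.* Fix $A$, and consider the terms of (5) with $j\le A/\eta=o(m)$. Their number is bounded in terms of $A$ and $B$.

We first compare the points of Lemma 7(a) that lie in $[0,j]$ with a Poisson process of rate $b$. Each point lies in $[0,j]$ with probability at most $j/m$. So replacing these points by a Poisson process of intensity $be^{su}$ costs at most $j/m$ in total variation. By the Hellinger bound, replacing that intensity by $b$ costs at most the square root of
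$$\int_0^jb(e^{su/2}-1)^2\,du\le bx^2e^{x/2}\frac{j^3}{m^2}\le\frac{C\eta j^3}{m^2}=o(1).$$

After this replacement, group the terms by the set $J$ of cycles outside the last block. Apply Lemma 8 with $Y_i=\mathrm{Poi}(bk_i)-k_i$, and use (1). The terms under consideration sum to
$$\sum_{J:\ \eta\sum_{i\in J}k_i\le A}\ \prod_{i\in J}(w_{k_i}-1)+o(1).$$
The unrestricted sum over $J$ equals $w(\sigma)$. By (1) and the count preceding (6), the omitted sets $J$ contribute an amount that tends to $0$ uniformly as $A\to\infty$. By Lemma 7(b) and (6), so do the omitted terms of (5).

Thus $R_x(\sigma)-w(\sigma)\to0$ uniformly. Since $w(\sigma)\ge\gamma_B$, the result follows. ∎

**Proposition 10.** *If $(m,x)$ is admissible, then $\mathbb E_UR_x\sim\zeta$.*

*Proof.* Since $R_x\ge0$, Lemma 5 and Proposition 9 give the lower bound. For the upper bound we use the exploration of van der Hofstad and Spencer [HS].

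Explore the graph in (3) from a root, processing one vertex per step. While the exploration continues, the other vertices are discovered at steps $\lceil E_v\rceil$, where the $E_v$ are independent exponential variables of rate $s$. The graph is connected exactly when $\#\{v:E_v\le k\}\ge k$ for every $k<m$.

The event that all $E_v\le m$ has probability $(1-e^{-x})^{m-1}$. So, by (3), $\mathbb E_UR_x$ is the probability of the same counting condition for $m-1$ independent points of density $ae^{-su}/m$ on $[0,m]$. In particular $\mathbb E_UR_x\le1$, which settles the case $x\to\infty$.

Suppose $x$ is bounded. Choose an integer $L=o(m)$ with $\eta L\to\infty$. The counting condition implies both of the following:

1. For every $k\le L$, the interval $[0,k]$ contains at least $k$ points.
2. For every $k\le L$, the interval $(m-k,m]$ contains fewer than $k$ points.

Realise the points as a Poisson process of intensity $ae^{-su}\in[b,a]$, which has total mass $m$, conditioned to have $m-1$ points. The middle interval has mass $m-O(L)$. So the conditioning multiplies the probability of the two events by at most
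$$\frac{\max_k\mathbb P(\mathrm{Poi}(m-O(L))=k)}{\mathbb P(\mathrm{Poi}(m)=m-1)}=1+o(1).$$

Without the conditioning, the two events are independent. The first has probability at most that of a $\mathrm{Poi}(a)$ branching process having more than $L$ individuals, namely
$$\theta(a)+\sum_{k>L}\frac{\mathbb P(\mathrm{Poi}(ka)=k-1)}k\le1-e^{-x}+CL^{-1/2}.$$
By the ballot theorem, the second has probability at most
$$\mathbb E\big(1-\mathrm{Poi}(bL)/L\big)_+\le1-b+L^{-1/2}.$$
Since $L^{-1/2}=o(\sqrt\eta)$, the product of these bounds is $(1+o(1))\zeta$. ∎

## 5. Fixing the number of transpositions

**Theorem 11.** *Suppose $m\to\infty$ and $r-m\to\infty$. Let $x$ satisfy*
$$\tfrac x2\coth\tfrac x2-1\sim\frac{r-m}m.\tag{7}$$
*Then the product of a uniform connected sequence of $r$ transpositions of $[m]$ is within $o(1)$ of $\nu_x^{(r)}$ in total variation. Moreover,*
$$\frac{A_m(r+1)}{(r+1)A_m(r)}\sim\frac mx.\tag{8}$$

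*Proof.* The left side of (7) is increasing in $x$. It is asymptotic to $x^2/12$ at $0$ and to $x/2$ at infinity. Thus (7) determines $x$ up to a factor $1+o(1)$, and $(m,x)$ is admissible.

By Lemma 5(c), we may choose $x$ conveniently. Put $\lambda=(m-1)\frac x2\coth\frac x2$ and solve $\lambda=r$. Then move $x$ by at most $1/m$, so that its distance from $\{2\pi,4\pi,\dots\}$ is at least $1/m$. We still have $\lambda=r+O(1)$.

Run the process in (3) until time $s=x/m$, conditioned on connectivity. Let $N$ be its number of steps. Given that the product is $\sigma$,
$$\mathbb E[z^N\mid\sigma]=\frac{K_{sz}(\sigma)}{K_s(\sigma)}=\Big(\frac{\varsigma(xz)}{\varsigma(x)}\Big)^{m-1}\frac{R_{xz}(\sigma)}{R_x(\sigma)}\qquad(z>0).\tag{9}$$
In Steps 1 and 2, $\sigma$ is any sequence of $B$-sparse permutations.

**Step 1: a central limit theorem.** With $y_k=(x/2\pi k)^2$, Euler's product gives
$$\frac{\varsigma(xz)}{\varsigma(x)}=z\prod_{k\ge1}\frac{1+y_kz^2}{1+y_k}.\tag{10}$$
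So the first factor in (9) is the generating function of a constant plus twice a sum of independent Bernoulli variables. Its mean is $\lambda$ and its variance is
$$v=(m-1)V(x),\qquad V(x)=\sum_k\frac{4y_k}{(1+y_k)^2}\asymp\psi.$$
In particular $v\to\infty$. For $z=e^{u/\sqrt v}$ with $u$ real and fixed, the second factor tends to $1$, by Proposition 9 and Lemma 5(c). Hence, given $\sigma$, the variable $(N-\lambda)/\sqrt v$ converges in law to a standard normal.

**Step 2: a local limit theorem.** Let $|\varphi|\le\pi/2$. From (10) and the identity $|1+ye^{2\mathrm i\varphi}|^2=(1+y)^2-4y\sin^2\varphi$,
$$|\varsigma(ue^{\mathrm i\varphi})|\le\varsigma(u)\,e^{-V(u)\sin^2\varphi/2}\qquad(u>0).\tag{11}$$
Thus $\Omega_\varphi\le\Omega_0\le e^{-\gamma\psi j}$. We claim that also
$$\Omega_\varphi\le e^{-\gamma m\psi\varphi^2}.\tag{12}$$

For $j>m/2$ this follows from the previous bound. For $j\le m/2$, put
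$$\beta=\frac{\varsigma(sj)}{\varsigma(x)}\le\beta_0:=\frac1{2\cosh(x/4)}.$$
Apply (11) to the largest block and superadditivity to the others. Then, by Jensen's inequality,
$$\Omega_\varphi^{1/m}\le(1-\beta)e^{-\gamma\psi\sin^2\varphi}+\beta\le\big((1-\beta_0)e^{-\gamma\psi}+\beta_0\big)^{\sin^2\varphi}.$$
Since $\beta_0\le\min(\frac12,e^{-x/4})$, the last bracket is at most $e^{-\gamma'\psi}$. This proves (12).

Next,
$$\frac{\varsigma(x)}{|\varsigma(xe^{\mathrm i\varphi})|}\le Ce^{C\psi\varphi^2\log m}.\tag{13}$$
For $x\le1$ the ratio is bounded, by (10). For $x>1$, use
$$|\varsigma(z)|^2=4\sinh^2(\operatorname{Re}z/2)+4\sin^2(\operatorname{Im}z/2).$$
The ratio is then at most $Ce^{x\varphi^2/4}$ when $|\varphi|\le\pi/3$. By our choice of $x$, it is at most $Cme^{x/2}$ otherwise. This proves (13).

Take the geometric mean of the two bounds on $\Omega_\varphi$. Lemma 7(c), (6), (13) and $R_x(\sigma)\ge\gamma_B$ then give, for large $m$,
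$$|\mathbb E[e^{\mathrm i\varphi N}\mid\sigma]|\le C_Be^{-\gamma v\varphi^2}\qquad(|\varphi|\le\pi/2).$$

Given $\sigma$, the parity of $N$ is fixed. For $k$ of that parity, Fourier inversion, Step 1 and dominated convergence give
$$\mathbb P(N=k\mid\sigma)=\frac1\pi\int_{-\pi/2}^{\pi/2}e^{-\mathrm ik\varphi}\,\mathbb E[e^{\mathrm i\varphi N}\mid\sigma]\,d\varphi=2g(k)+o(v^{-1/2}),$$
uniformly in $k$. Here $g$ is the normal density with mean $\lambda$ and variance $v$.

**Step 3: conditioning on $N=r$.** By (3), Propositions 9 and 10, and Lemma 5(a),
$$\mathbb P(\sigma,\,N=k)\sim\nu_x^{(k)}(\sigma)\,g(k).\tag{14}$$
This holds uniformly for $k=\lambda+O(\sqrt v)$ and $B$-sparse $\sigma$ of sign $(-1)^k$.

Put $P(k)=\mathbb P(N=k)$. Summing (14) over $\sigma$ and letting $B\to\infty$ gives $P(k)\ge(1-o(1))g(k)$ in this range. Since $P$ has total mass one, it follows that
$$\sum_k|P(k)-g(k)|\to0.\tag{15}$$

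To bound $P(r)$ from above we use log-concavity. In any matroid, the numbers of independent sets of each size form a log-concave sequence [AHK]. Apply this to the cographic matroid of the complete graph on $[m]$ with every edge repeated $M$ times. The independent sets are the complements of connected spanning subgraphs, so the numbers of such subgraphs with $k$ edges are log-concave in $k$. Dividing by $M^k$ and letting $M\to\infty$ shows that $A_m(k)/k!$ is log-concave. Hence so is $P(k)\propto A_m(k)s^k/k!$.

Fix $\delta>0$. By (15), there are integers
$$k'\in r+[\delta,2\delta]\sqrt v,\qquad k''\in r+[3\delta,4\delta]\sqrt v$$
at which $P\sim g$. For $k\in\{r,r+1\}$, log-concavity gives
$$P(k)\le P(k')\Big(\frac{P(k')}{P(k'')}\Big)^{(k'-k)/(k''-k')}\le(1+O(\delta^2)+o(1))\,g(k).$$
Thus $P(r)\sim P(r+1)\sim g(r)$, which gives (8).

Dividing (14) by $P(r)$ gives $\mathbb P(\sigma\mid N=r)\sim\nu_x^{(r)}(\sigma)$, uniformly over $B$-sparse $\sigma$ of sign $(-1)^r$. Lemma 5(b) finishes the proof. ∎

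## 6. Proof of Theorem 1

Write $m=|\Lambda_t|$ and $r=r_t$. We use the following classical facts [ER; JLR, Chapter 5], all holding in probability.

- If $c\to c_0\in(1,\infty)$, then $m\sim\theta n$ and $r\sim c\theta(2-\theta)n/2$. All other components have size $O(\log n)$.
- If $c\to\infty$, then $m\sim n$ and $r\sim t$.
- If $c=1+\epsilon$ with $\epsilon\to0$ and $\epsilon^3n\to\infty$, then $m\sim2\epsilon n$ and $r-m\sim\frac23\epsilon^3n$.

For bounded $c$, the number of loops and repeated edges is bounded in probability, so the results for simple graphs apply.

**(a) and (b).** In each case, $x=c\theta$ satisfies (7). Indeed $\frac x2\coth\frac x2=\frac{a+b}2=\frac{c(2-\theta)}2$, and in the third case $x\sim2\epsilon$. Under the conditioning in (a), the $r$ steps inside $\Lambda_t$ form a uniform connected sequence. Theorem 11 gives (a), and Lemma 5(d) gives (b).

**(c).** We first show that the laws of $(\Lambda_t,r_t)$ and $(\Lambda_t,r_t+1)$ are at total variation distance $o(1)$.

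Suppose $c_0<\infty$. A given $m$-set $\Lambda$ is a component with $r$ non-lazy steps with probability
$$\mu(\Lambda,r)=\binom tr2^rA_m(r)\big((n-m)^2+m\big)^{t-r}n^{-2t}.$$
On sets with $m\ge\theta n/2$, this measure differs from the law of $(\Lambda_t,r_t)$ by total mass $o(1)$. This is because there are always at most $2/\theta$ such components, and with high probability exactly one. For the typical values of $(m,r)$ listed above, (8) gives
$$\frac{\mu(\Lambda,r+1)}{\mu(\Lambda,r)}\sim\frac{2(t-r)}{(n-m)^2}\cdot\frac mx\to1.$$
This proves the claim for $c_0<\infty$.

Suppose $c_0=\infty$. The number of non-lazy steps is binomial with variance tending to infinity, so adding one to it changes its law by $o(1)$. An extra step falls inside $\Lambda_t$ with probability $1-o(1)$. This proves the claim in this case too.

Thus the parity of $r_t$ is asymptotically fair given $\Lambda_t$. By (a) and Lemma 5(a), the conditional law of $X_t|_{\Lambda_t}$ is within $o(1)$ of $\nu_x$, in probability.

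Under $U$, the counts $N_k$ converge jointly to independent variables $Z_k\sim\mathrm{Poi}(1/k)$. Ignoring the cycles longer than $L$ changes $w$ by at most $\sum_{k>L}(1-w_k)/k$ in $L^1(U)$. Therefore
$$d_{TV}(\nu_x,U)=\tfrac12\,\mathbb E\Big|\zeta^{-1}\prod_kw_k^{Z_k}-1\Big|+o(1).$$
By (2), $\zeta^{-1}\prod_kw_k^{Z_k}$ is the density of $\bigotimes\mathrm{Poi}(w_k/k)$ with respect to $\bigotimes\mathrm{Poi}(1/k)$. It is nonconstant and almost surely positive, so $0<\Delta(c)<1$.

As $c\to\infty$, we have $1-w_1\sim ce^{-c}$, while (1) gives $\sum_{k\ge2}(1-w_k)=O(c^2e^{-2c})$. Since $d_{TV}(\mathrm{Poi}(1-\delta),\mathrm{Poi}(1))\sim\delta/e$ as $\delta\to0$, we obtain $\Delta(c)\sim ce^{-c-1}$. ∎

## 7. Proof of Theorem 2

Write $X=X_t$ and $\tau=(1\,2)$. In (a) and (b), the triangle inequality reduces the maximum defining $\kappa_t$ to neighbouring pairs. By invariance, $1-\kappa_t=W_1(X,\tau X)$.

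The laws of $X$ and $\tau X$ give equal mass to each pair $\{\sigma,\tau\sigma\}$. Couple them maximally within each pair. This coupling is maximal overall, and its two outcomes are at distance at most one. Hence
$$1-\kappa_t=d_{TV}(X,\tau X).$$

**The sign.** Let $\mathcal G$ be generated by $\Lambda_t$ and the ordered list of non-lazy steps outside it. We claim that, in probability,
$$\mathbb E[(-1)^t\operatorname{sgn}X\mid\mathcal G]\to\rho,\qquad\text{where }\rho=e^{-c}\text{ in (a) and }\rho=0\text{ in (b)}.\tag{16}$$

In (a), let $L$ be the number of lazy steps, so that $(-1)^t\operatorname{sgn}X=(-1)^L$. The sum $u=L+r_t$ is $\mathcal G$-measurable, and
$$\mathbb P(L=l\mid\mathcal G)\propto\frac{(n/2)^l}{l!}\cdot\frac{A_m(u-l)}{(u-l)!}.$$
By (8), the ratio of the terms $l+1$ and $l$ tends to $c/(2(l+1))$. Since $L$ is tight, its conditional law tends to $\mathrm{Poi}(c/2)$. This gives (16).

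In (b), $\mathbb P(r_t=k\mid\mathcal G)\propto A_m(k)s^k/k!$, with $s=t/\binom n2\sim c/n$. By (8), consecutive terms have ratio $1+o(1)$ throughout the typical range of $k$. This again gives (16). Theorem 1(a) holds for this walk with the same proof.

**Upper bound on the distance.** Let $E=\{1,2\in\Lambda_t\}$, so that $\mathbb P(E)\to\theta^2$. On $E$, multiplication by $\tau$ affects only $X|_{\Lambda_t}$.

For uniform $\sigma\in S_m$, the cycles through $1$ and $2$, in both $\sigma$ and $\tau\sigma$, are longer than $\sqrt m$ with high probability. All other cycles agree. So $\mathbb E_U|w(\tau\sigma)-w(\sigma)|\to0$. Multiplication by $\tau$ therefore exchanges $\nu_x^{(0)}$ and $\nu_x^{(1)}$, up to $o(1)$ in total variation.

By Theorem 1(a) and (16), on $E$ the conditional laws of $X$ and $\tau X$ given $\mathcal G$ are at distance $\rho+o(1)$, in probability. Hence
$$d_{TV}(X,\tau X)\le1-\theta^2+\theta^2\rho+o(1).$$

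**Lower bound on the distance.** Let $\mathcal S$ be the set of permutations in which one of $1,2$ lies in a cycle of length at most $\sqrt n$ that does not contain the other. The sets $\mathcal S$ and $\tau\mathcal S$ are disjoint.

By Theorem 1(a) and the bound on the other components, the events $\{X\in\mathcal S\}$ and $E^c$ differ by an event of probability $o(1)$. If $\tau X\in\mathcal S$, then $X^k(1)=2$ or $X^k(2)=1$ for some $k\le\sqrt n$. By conjugation invariance, this has probability at most $2\sqrt n/(n-1)$.

Define $f=1$ on $\mathcal S$, $f=-1$ on $\tau\mathcal S$, and $f=(-1)^t\operatorname{sgn}$ elsewhere. Then $f(\tau\sigma)=-f(\sigma)$, so
$$d_{TV}(X,\tau X)\ge\mathbb Ef(X)=1-\theta^2+\theta^2\rho+o(1).$$
This proves (a) and (b).

**(c).** The bound $\liminf\kappa_t\ge\theta^4$ is [BS, Theorem 1.2]. For the converse, let $\tau'=(1\,2)(3\,4)$. Let $\mathcal S'$ be the set of permutations in which one of $1,2,3,4$ lies in a cycle of length at most $\sqrt n$ containing none of the other three.

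Considering small components gives $\mathbb P(X\in\mathcal S')\ge1-\theta^4-o(1)$. As above, $\mathbb P(\tau'X\in\mathcal S')=o(1)$. Since $X$ and $\tau'X$ have the same deterministic sign, unequal outcomes in any coupling are at distance at least $2$. Hence $W_1(X,\tau'X)\ge2(1-\theta^4)-o(1)$, while $d(\mathrm{id},\tau')=2$. ∎

## 8. Proof of Theorem 3

**Lemma 12.** *Uniformly for $0.9\log m\le x\le4\log m$,*
$$\mathbb E_U\big|R_x-1+(x+1)e^{-x}N_1\big|=O(m^{-3/2}).$$

*Proof.* Under $U$, the expected number of ordered invariant partitions with prescribed block sizes is $1$. So the expected number of terms in (5) with deficiency $j$ is at most $2^j$.

By Lemma 7(b), the terms with $j\ge20$ contribute at most $\sum_{j\ge20}(4m^{-0.15})^j=O(m^{-3})$ in $L^1(U)$. For $2\le j<20$, Lemma 7(a) gives
$$W(\alpha)\le\mathbb P(G+\Xi(20)\ge2)=O(x^2e^{-2x}).$$
There are $N_1$ terms with $j=1$. Each has negative sign and
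$$W(\alpha)=\mathbb P(G+\Xi(1)\ge1)=(x+1)e^{-x}+O(m^{-3/2}).$$
The term with $j=0$ equals $1$. ∎

Embed the walk in continuous time: each pair rings at rate $1$, and each loop at rate $1/2$. This does not change the law of $X_T$. Put
$$m=n-1,\qquad x=sm,\qquad y=ne^{-x}.$$
Let $I$ be the interval of times $s$ for which $n^{-2}\le y\le3\log n$. All estimates below are uniform on $I$. By (3) and Lemma 12, the graph of the process on $n-O(1)$ cards is connected at time $s$ with probability $(1+o(1))e^{-y}$.

**Configurations in which all cards are touched.** Consider the process on $k\in\{n-1,n\}$ cards at a time $s\in I$. If every card has been touched, one of the following four cases occurs. Densities are taken with respect to $U$ on $S_k$, and their errors are measured in $L^1(U)$.

1. *The graph is connected.* This has probability $(1+o(1))e^{-y}$. By Lemma 12, the conditional density of the permutation is
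$$1-\frac{(x+1)y}n(N_1-1)+O(n^{-3/2}).$$

2. *There are two components, one of them a single vertex carrying a loop.* This has probability
$$(1+o(1))\,ke^{-s(k-1)}(1-e^{-s/2})\,e^{-y}\sim\frac{xy}{2n}e^{-y}.$$
By Lemma 12, the permutation of the other cards is asymptotically uniform. So the conditional density is $N_1+o(1)$.

3. *There are two components, one of them of size two.* This has probability
$$(1+o(1))\binom k2e^{-2s(k-2)}(1-e^{-s})\,e^{-y}\sim\frac{xy^2}{2n}e^{-y}.$$
The pair forms a $2$-cycle with conditional probability $1-O(s)$. So the conditional density is $2N_2+o(1)$.

4. *There is a component of size in $[3,k/2]$, or there are at least two small components of the kinds in cases 2 and 3.* This has probability at most $n^{-2+o(1)}$, as we now check.

The expected number of pairs of small components of those kinds is at most $n^{-2+o(1)}$, by the computations in cases 2 and 3. The expected number of components of size $l$ is at most
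$$\binom kl\,l^{l-2}s^{l-1}e^{-sl(k-l)}.$$
This is at most $n^{1-l+o(1)}$ for $3\le l\le6$, and at most $n\,(n^{-1/2+o(1)})^l$ for $7\le l\le k/2$. Summing over $l$ gives the bound in case 4.

Taking $k=n$ at the left endpoint of $I$ gives $\mathbb P(T\le\min I)\le n^{-2+o(1)}$. A union bound gives $\mathbb P(T>\max I)\le n^{-2}$. The last two untouched cards are touched simultaneously with probability $O(1/n)$.

**The permutation just before $T$.** For $\sigma\in S_m$, let $\mu(\sigma)$ be the probability that $T\in I$, that exactly one card is untouched just before $T$, and that the other cards, relabelled in order, are then permuted by $\sigma$. The measure $\mu$ has mass $1-O(1/n)$, and
$$\mu(\sigma)=\int_In\big(n-\tfrac12\big)e^{-s(n-1/2)}\;\mathbb P_m(\text{all cards are touched and the product is }\sigma\text{ at time }s)\,ds,$$
where $\mathbb P_m$ refers to the process on $m$ cards.

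We have $n(n-\frac12)e^{-s(n-1/2)}\,ds=(1+o(1))\,|dy|$. Since $x=\log n-\log y$, integration over $n^{-2}\le y\le3\log n$ gives
$$\int xye^{-y}\,dy\sim\log n,\qquad\int xy^2e^{-y}\,dy\sim2\log n.$$
Integrating the four cases, we obtain in $L^1(U)$
$$\frac{d\mu}{dU}=\text{constant}+\frac{\log n}n\Big(-N_1+\tfrac12N_1+2N_2\Big)+o\Big(\frac{\log n}n\Big).$$
The total mass determines the constant, because $\mathbb E_UN_1=1$ and $\mathbb E_UN_2=\frac12$. Thus
$$\frac{d\mu}{dU}=1+\frac{\log n}{2n}(4N_2-N_1-1)+o\Big(\frac{\log n}n\Big).\tag{17}$$

**The last step.** Up to an error $O(1/n)$ in total variation, the last step transposes the untouched card with an independent uniform element of $[n]$. This operation sends the uniform measure on $S_{n-1}$ to the uniform measure on $S_n$. Under the uniform measure, it changes $N_1$ and $N_2$ by $O(1/n)$ in $L^1$.

Hence (17) also holds for the density of $X_T$ on $S_n$, and
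$$d_{TV}(X_T,U)=\frac{\log n}{4n}\big(\mathbb E_U|4N_2-N_1-1|+o(1)\big).$$
Finally, $(N_1,N_2)$ converges in law to $(Z_1,Z_2)$ with bounded second moments. This proves Theorem 3. ∎

## References

- [AHK] K. Adiprasito, J. Huh, E. Katz, *Hodge theory for combinatorial geometries*, Ann. of Math. 188 (2018).
- [BK] N. Berestycki, G. Kozma, *Cycle structure of the interchange process and representation theory*, arXiv:1205.4753.
- [BS] N. Berestycki, B. Şengül, *Cutoff for conjugacy-invariant random walks on the permutation group*, Probab. Theory Related Fields 173 (2019); arXiv:1410.4800.
- [BSZ] N. Berestycki, O. Schramm, O. Zeitouni, *Mixing times for random k-cycles and coalescence-fragmentation chains*, Ann. Probab. 39 (2011).
- [Bl] O. Blumberg, *A coupling argument for the random transposition walk*, arXiv:1109.3915.
- [CLW] G. Chapuy, B. Louf, H. Walsh, *Random partitions under the Plancherel–Hurwitz measure, high genus Hurwitz numbers and maps*, arXiv:2206.11315.
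- [DS] P. Diaconis, M. Shahshahani, *Generating a random permutation with random transpositions*, Z. Wahrsch. Verw. Gebiete 57 (1981).
- [ER] P. Erdős, A. Rényi, *On the evolution of random graphs*, Publ. Math. Inst. Hungar. Acad. Sci. 5 (1960).
- [F] W. Feller, *An Introduction to Probability Theory and Its Applications*, Vol. II, 2nd ed., Wiley, 1971.
- [HS] R. van der Hofstad, J. Spencer, *Counting connected graphs asymptotically*, European J. Combin. 27 (2006).
- [JLR] S. Janson, T. Łuczak, A. Ruciński, *Random Graphs*, Wiley, 2000.
- [JS] V. Jain, M. Sawhney, *Hitting time mixing for the random transposition walk*, Probab. Theory Related Fields (2026); arXiv:2410.23944.
- [LT] B. Louf, L. Teyssier, *Very high genus double Hurwitz numbers via mixing times*, arXiv:2610.16818.
- [O1] A. Okounkov, *Toda equations for Hurwitz numbers*, Math. Res. Lett. 7 (2000).
- [O2] A. Okounkov, *Generating functions for intersection numbers on moduli spaces of curves*, Int. Math. Res. Not. (2002).
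- [S] O. Schramm, *Compositions of random transpositions*, Israel J. Math. 147 (2005).
- [T] L. Teyssier, *Limit profile for random transpositions*, Ann. Probab. 48 (2020); arXiv:1905.08514.
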